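\documentclass[10pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}

\newtheorem{Lem}{\bf LEMMA}[section]
\newtheorem{Pro}{\bf PROPOSITION}[section]
\newtheorem{Cor}{\bf COROLLARY}[section]

\newcommand{\T}{\mathbb{T}}
\newcommand{\ot}{\mathrm{ot}}

\title{SATURATED TOWERS OF NORMAL IDEALS FROM ONE WOODIN CARDINAL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract} Let $\delta$ be a Woodin cardinal and $\kappa<\delta$ a regular uncountable cardinal.
We construct a $\delta$-saturated tower of normal ideals of height $\delta$ with critical point
$\kappa$, and deduce that $\kappa$ is generically almost huge, with target $\delta$, by a forcing that
satisfies the $\delta$-chain condition.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Let $\kappa$ be a regular uncountable cardinal and $\delta>\kappa$ an inaccessible cardinal. A tower of
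height $\delta$ is a sequence of normal ideals on the sets $P_\kappa(V_\alpha)$, $\alpha<\delta$, that
project onto one another. It is $\delta$-saturated if the associated forcing satisfies the
$\delta$-chain condition. Such a tower yields a generic elementary embedding $j:V\rightarrow M$ with
$M$ closed under sequences of length less than $\delta$.

By results of Woodin [12] (see also [9] and [3]), if $\delta$ is a Woodin cardinal, then the tower of
nonstationary ideals yields an embedding with this much closure. That tower is presaturated, but it is
not $\delta$-saturated, as can be seen from the theorem of Foreman and Magidor [5] on mutual
stationarity in cofinality $\omega$. Other precipitous towers are studied in [4] and [1]. For
$\kappa=\omega_1$, saturation costs no more than presaturation: by results of Shelah and of Woodin (see
[13]), one Woodin cardinal suffices to force a saturated ideal on $\omega_1$. For
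$\kappa=\omega_2$, the constructions of saturated ideals go back to Kunen [8] and Magidor (see [3]) and
start from an almost huge cardinal, and it is a well-known problem whether less will do. As far as we
know, the same hypothesis has been needed until now for a $\delta$-saturated tower with critical point
$\omega_2$, which is obtained by collapsing an almost huge cardinal with target $\delta$ to $\omega_2$.

We solve the problem for towers. We will show that if $\delta$ is Woodin, then every regular
uncountable $\kappa<\delta$ is the critical point of a $\delta$-saturated tower of height $\delta$ for
which $j(\kappa)=\delta$ (Proposition 3.1). No preparatory forcing and no assumption on cardinal
arithmetic is involved, and $\kappa$ may be the successor of a singular cardinal. Moreover the tower
can be made to project onto any given normal ideal on $P_\kappa(\lambda)$, $\lambda<\delta$
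(Corollary 3.1). It follows for instance that if $\lambda<\delta$ is a singular strong limit cardinal of
any cofinality, then a forcing with the $\delta$-chain condition turns $\delta$ into $\lambda^+$ and
adds no bounded subset of $\lambda$ (Corollary 3.2). The hypothesis is essentially optimal in
consistency strength, since by Steel [10, \S7] a generic almost huge embedding, with a measurable
cardinal above the forcing, gives an inner model with a Woodin cardinal. The problem for a single ideal
is not solved here: we do not obtain an $\omega_3$-saturated ideal on $\omega_2$.

The catching of antichains by end-extensions of elementary submodels comes from Foreman, Magidor and
Shelah [6] and from Woodin [12], and the hull used in Lemma 2.2 is modelled on Woodin's. The chain
condition is derived as for Woodin's extender algebra, and Lemma 2.1 terminates for the same reason as
a genericity iteration (see [11] and [2]). What we add is a maximality condition on submodels, similar
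to existential closedness in model theory and defined by recursion on the inaccessible cardinals. It
takes the place of an iterability hypothesis, and it works for uncountable submodels.

\section{Basic material}

{\bf In all that follows $\kappa$ is a regular uncountable cardinal and $\delta>\kappa$ is a Woodin
cardinal.}
\\

Given $D\subseteq V_\delta$, a cardinal $\gamma<\delta$ is {\sl $D$-strong} if for every $\eta<\delta$
there is a short extender $E\in V_\delta$ whose ultrapower embedding $j:V\rightarrow M$ has critical
point $\gamma$ and satisfies
$$j(\gamma)>\eta,\qquad V_\eta\subseteq M,\qquad j(D\cap V_\gamma)\cap V_\eta=D\cap V_\eta.$$
Such a $\gamma$ is measurable. The three requirements can be read off from $j|V_{\gamma+1}$, which is
definable from $E$ in $V_\delta$.

\begin{Lem}([7, Theorem 26.14]) {\sl $\delta$ is inaccessible, and for every $D\subseteq V_\delta$ the
$D$-strong cardinals are unbounded in $\delta$.}
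\end{Lem}

For an infinite set $W$, $P_\kappa(W)$ is the collection of all subsets of $W$ of size less than
$\kappa$. A set $T\subseteq P_\kappa(W)$ is {\sl stationary} if for every
$F:W^{<\omega}\rightarrow W$, some member of $T$ is closed under $F$. (This agrees with Jech's notion
when $x\cap\kappa\in\kappa$ for all $x\in T$.) The nonstationary sets form an ideal that is countably
complete, fine and normal. ``Almost all'' refers to this ideal. We write $\ot(x)$ for the order type of
a set $x$ of ordinals.

A {\sl condition} is a pair $p=(\alpha,a)$ with $\kappa\leq\alpha<\delta$ and
$a\subseteq P_\kappa(V_\alpha)$. A set $X$ {\sl meets} $p$ if $p\in X$ and $X\cap V_\alpha\in a$. It
{\sl catches} a set $D$ if it meets some condition in $D$. Observe that if $p\in V_\eta$, then $X$
meets $p$ just in case $X\cap V_\eta$ does.

Let $S\subseteq P_\kappa(V_{\delta+1})$ be stationary. For a condition $p$, let $S_p$ be the set of all
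$X\in S$ that meet $p$. For $\kappa\leq\alpha<\delta$, put
$$J^S_\alpha=\{a\subseteq P_\kappa(V_\alpha):S_{(\alpha,a)}\hbox{ is nonstationary}\}.$$
These ideals are countably complete, fine and normal, and $J^S_\alpha$ is the projection of $J^S_\eta$
whenever $\alpha<\eta$. Thus they form a tower. The associated forcing $\T(S)$ consists of all $p$ such
that $S_p$ is stationary, with $p\leq q$ if $S_p\setminus S_q$ is nonstationary. Two members $p,q$ of
$\T(S)$ are compatible exactly when $S_p\cap S_q$ is stationary.

If $G$ is $\T(S)$-generic over $V$, the {\sl generic ultrapower} $j:V\rightarrow M$ is the direct limit
of the ultrapowers of $V$ by the $V$-ultrafilters $\{a:(\alpha,a)\in G\}$. Its elements have the form
$[f]$, where $f\in V$ is a function on some $P_\kappa(V_\alpha)$. For such an $f$ and $X\in S$, we
abbreviate $f(X\cap V_\alpha)$ to $f(X)$. When $M$ is well-founded we take it to be transitive.

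\begin{Lem}(see [1] and [3])
\begin{enumerate}[i)]
\item {\sl A member $p$ of $\T(S)$ forces that $M\models\varphi([f_1],\ldots,[f_n])$ if and only if
$\varphi(f_1(X),\ldots,f_n(X))$ holds for almost all $X\in S_p$.}
\item {\sl Suppose $M$ is well-founded. Then the identity function on $P_\kappa(V_\alpha)$ represents
$j''V_\alpha$, and for $\eta\leq\alpha$ the function $x\mapsto\ot(x\cap\eta)$ represents $\eta$.}
\end{enumerate}
\end{Lem}

The next lemma is the usual disjointing argument (see [3]).

\begin{Lem} {\sl Suppose $\T(S)$ satisfies the $\delta$-chain condition. Then $M$ is well-founded, and
it is closed in $V[G]$ under sequences of length less than $\delta$.}
\end{Lem}

{\bf Proof.} Let $D$ be a maximal antichain, and pick $\alpha$ with $\kappa\leq\alpha<\delta$ and
$D\subseteq V_\alpha$. Let $b$ be the set of all $x\in P_\kappa(V_\alpha)$ that do not catch $D$. Then
$S_{(\alpha,b)}$ is disjoint from $S_p$ for each $p\in D$, so it is nonstationary. By normality, the
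set of all $X\in S$ that meet two members of $D$ is nonstationary as well. Hence almost every $X\in S$
meets exactly one member of $D$.

Now let $\tau$ be a name for an element of $M$. There are a maximal antichain $D$ and functions $f_p$
for $p\in D$ such that $p$ forces $\tau=[f_p]$. As $|D|<\delta$, we may assume that
$D\subseteq V_\alpha$ and that each $f_p$ has domain $P_\kappa(V_\alpha)$. Set $f(x)=f_p(x)$ if $p$ is
the only member of $D$ met by $x$, and $f(x)=0$ if there is no such $p$. Then $\tau=[f]$ is forced.

If some $p$ forced that $M$ is ill-founded, we would thus get functions $f_n$ such that for each
$n<\omega$, $f_{n+1}(X)\in f_n(X)$ for almost all $X\in S_p$. This contradicts countable completeness.
Finally, let $\eta<\delta$, and let $\tau_i$ for $i<\eta$ be names for elements of $M$. Choose
$\alpha\geq\eta$ and functions $f_i$ on $P_\kappa(V_\alpha)$ so that each $\tau_i=[f_i]$ is forced, and
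put $g(x)=\langle f_i(x):i\in x\cap\eta\rangle$. Then $[g]$ is the function on $j''\eta$ that sends
$j(i)$ to $[f_i]$. Composing it with the increasing enumeration of its domain, we see that
$\langle[f_i]:i<\eta\rangle\in M$. \hfill$\square$
\\

For $R\subseteq V_\delta$ and $s\in V_\delta$, let $R_s=\{t:(s,t)\in R\}$. Given
$X\prec V_{\delta+1}$ and $z\subseteq V_\delta$, put
$$X[z]=\{R_s:R\in X\hbox{ and }s\in z^{<\omega}\}.$$
Note that $|X[z]|<\kappa$ if $|X|<\kappa$ and $|z|<\kappa$.

\begin{Lem}
\begin{enumerate}[i)]
\item {\sl $X[z]$ is the least elementary submodel of $V_{\delta+1}$ that includes $X\cup z$.}
\item {\sl Suppose $\gamma\in X\cap\delta$ is a limit ordinal and $z\subseteq V_\gamma$. Then every
member of $X[z]\cap V_\gamma$ has the form $f(s)$, where $f\in X\cap V_{\gamma+1}$ is a function and
$s\in z^{<\omega}$.}
\item {\sl Suppose $X=N\cap V_{\delta+1}$, where $N\prec H_\theta$ for a large regular $\theta$ and
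$\delta\in N$. Then $X[z]$ is closed under every $F:V_{\delta+1}^{<\omega}\rightarrow V_{\delta+1}$ that
belongs to $N$.}
\end{enumerate}
\end{Lem}

{\bf Proof.} The sets $\{\emptyset\}\times w$ for $w\in X$ show that $X\subseteq X[z]$, and the set
$\{(\langle v\rangle,t):t\in v\in V_\delta\}$ shows that $z\subseteq X[z]$. Fix a formula $\varphi$,
members $R^1,\ldots,R^n$ of $X$, and $l_1,\ldots,l_n<\omega$. By choice, there is $R\subseteq V_\delta$
such that whenever $s_i\in(V_\delta)^{l_i}$ for each $i$ and
$V_{\delta+1}\models\exists w\,\varphi(w,R^1_{s_1},\ldots,R^n_{s_n})$, a witness is given by $R_s$,
where $s$ is the concatenation of the $s_i$. This property of $R$ is first order over $V_{\delta+1}$,
so some such $R$ lies in $X$. By the Tarski--Vaught test, $X[z]\prec V_{\delta+1}$. Minimality is
clear, and (i) follows. For (ii), given $R\in X$, let $f=\{(s,R_s):s\in V_\gamma$ and
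$R_s\in V_\gamma\}$. For (iii), argue as for (i), with $R\in N$ chosen so that
$R_s=F(R^1_{s_1},\ldots,R^n_{s_n})$. \hfill$\square$

\section{Good models}

{\bf In this section $\beta$ is a fixed ordinal with $\kappa\leq\beta<\delta$.}
\\

By a {\sl level} we mean an inaccessible cardinal greater than $\beta$. For a level $\gamma$, a
{\sl $\gamma$-model} is a set $Z\prec V_{\gamma+1}$ such that $|Z|<\kappa$ and $\kappa,\beta\in Z$. If
$\nu\in Z\cap\gamma$ is a level, then $Z|\nu=Z\cap V_{\nu+1}$ is a $\nu$-model. A $\gamma$-model $Z'$
is an {\sl end-extension} of $Z$ if $Z\subseteq Z'$ and $Z'\cap V_\eta=Z\cap V_\eta$ for all
$\eta\in Z\cap\gamma$.

We define two properties of a $\gamma$-model $Z$ by recursion on $\gamma$.
\begin{itemize}
\item $Z$ is {\sl good} if $Z|\nu$ is maximal for every level $\nu\in Z\cap\gamma$.
\item $Z$ is {\sl maximal} if it catches every $D\in Z$ that is caught by some good end-extension of
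$Z$.
\end{itemize}
Whether $Z$ is good depends only on $Z\cap V_\gamma$. The only parameters of the recursion are $\kappa$
and $\beta$, and up to stage $\gamma$ it takes place inside $V_{\gamma+\omega}$. So an inner model that
includes $V_{\gamma+\omega}$ has the same good $\gamma$-models and the same maximal $\gamma$-models as
$V$.

\begin{Pro}
\begin{enumerate}[i)]
\item {\sl For every $\delta$-model $X$, there is a good $\delta$-model $X^*\supseteq X$ with
$X^*\cap V_\beta=X\cap V_\beta$.}
\item {\sl For every $D\subseteq V_\delta$, there is $\gamma<\delta$ such that any good $\delta$-model
that contains $D$ and $\gamma$ and catches $D$ also catches $D\cap V_\gamma$.}
\item {\sl Let $\kappa\leq\alpha<\delta$ and $f:P_\kappa(V_\alpha)\rightarrow\kappa$. Then there is
$\mu<\delta$ such that $f(X\cap V_\alpha)<\ot(X\cap\mu)$ for any good $\delta$-model $X$ that contains
$\alpha$, $f$ and $\mu$.}
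\end{enumerate}
\end{Pro}

In view of Lemma 1.1, the three assertions are contained in Lemmas 2.1, 2.2 and 2.3, respectively.
\\

Given a $\gamma$-model $Z$ and $\eta\in Z\cap\gamma$, say that $Z$ is {\sl good through $\eta$} if
$Z|\nu$ is maximal for every level $\nu\in Z$ with $\nu\leq\eta$. Trivially, $Z$ is good through
$\beta$.

\begin{Lem} {\sl Let $X$ be a $\delta$-model. Then there is a good $\delta$-model $X^*\supseteq X$ such
that $X^*\cap V_\eta=X\cap V_\eta$ whenever $X$ is good through $\eta$.}
\end{Lem}

{\bf Proof.} We build an increasing, continuous chain of $\delta$-models $X_\xi$, $\xi<\kappa$, starting
with $X_0=X$ and stopping as soon as a good model is reached. Suppose $X_\xi$ is not good. Let
$\gamma_\xi$ be the least level $\gamma\in X_\xi\cap\delta$ such that $X_\xi|\gamma$ is not maximal.
Choose $D_\xi\in X_\xi|\gamma_\xi$ and a good end-extension $Z_\xi$ of $X_\xi|\gamma_\xi$ so that
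$D_\xi$ is caught by $Z_\xi$ and not by $X_\xi$. Set
$$X_{\xi+1}=X_\xi[Z_\xi\cap V_{\gamma_\xi}].$$
Every function in $X_\xi|\gamma_\xi$ belongs to $Z_\xi$, so Lemma 1.4 (ii) gives
$$X_{\xi+1}\cap V_{\gamma_\xi}=Z_\xi\cap V_{\gamma_\xi}.\eqno(1)$$
In particular,
$$X_{\xi+1}\cap V_\eta=X_\xi\cap V_\eta\quad\hbox{for all }\eta\in X_\xi\cap\gamma_\xi.\eqno(2)$$

{\bf Claim 1.} {\sl If $\zeta<\xi$ and $\gamma_\xi$ is defined, then $\gamma_\zeta\leq\gamma_\xi$.}
\\

{\bf Proof of Claim 1.} We use induction on $\xi$. Let $\zeta<\xi$, and let
$\nu\in X_\xi\cap\gamma_\zeta$ be a level. We have to check that $X_\xi|\nu$ is maximal. If
$\xi=\sigma+1$, then $\nu<\gamma_\sigma$ by the induction hypothesis. By (1),
$X_\xi|\nu=Z_\sigma|\nu$, and this model is maximal because $Z_\sigma$ is good. If $\xi$ is a limit
ordinal, pick $\sigma$ with $\zeta\leq\sigma<\xi$ and $\nu\in X_\sigma$. By the induction hypothesis,
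$\nu+1<\gamma_\tau$ whenever $\sigma\leq\tau<\xi$. Hence $X_\xi|\nu=X_\sigma|\nu$ by (2), and this model
is maximal because $\nu<\gamma_\sigma$. \hfill$\square$
\\

{\bf Claim 2.} {\sl The construction stops at some $\xi<\kappa$.}
\\

{\bf Proof of Claim 2.} Suppose it does not. For each limit $\xi<\kappa$, the pair $(\gamma_\xi,D_\xi)$
lies in $X_\sigma$ for some $\sigma<\xi$. By Fodor's lemma one $\sigma$ works for $\kappa$ many $\xi$.
As $|X_\sigma|<\kappa$, there are $\xi<\xi'$ with $\gamma_\xi=\gamma_{\xi'}$ and $D_\xi=D_{\xi'}$. By
(1), $X_{\xi+1}$ meets some $(\alpha,a)\in D_\xi$. Then $\alpha\in X_{\xi+1}\cap\gamma_\xi$, so
$X_{\xi'}\cap V_\alpha=X_{\xi+1}\cap V_\alpha$ by Claim 1 and (2). Thus $X_{\xi'}$ catches $D_{\xi'}$,
contrary to the choice of $D_{\xi'}$. \hfill$\square$
\\

Let $X^*$ be the last model of the chain. If $X$ is good through $\eta$, then by Claim 1 every
$\gamma_\xi$ exceeds $\eta$, and therefore $X^*\cap V_\eta=X\cap V_\eta$ by (2). \hfill$\square$

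\begin{Lem} {\sl Let $D\subseteq V_\delta$, and let $\gamma>\beta$ be $D$-strong. Suppose $X$ is a good
$\delta$-model that contains $D$ and $\gamma$ and catches $D$. Then $X$ catches $D\cap V_\gamma$.}
\end{Lem}

{\bf Proof.} Put $Z=X|\gamma$ and $C=D\cap V_\gamma$. Then $Z$ is maximal and $C\in Z$. So it is enough
to find a good end-extension of $Z$ that catches $C$.
\\

{\bf Claim.} {\sl There are an end-extension $Z'$ of $Z$ and an ordinal $\eta\in Z'\cap\gamma$ such that
$Z\cap\gamma\subseteq\eta$, $Z'$ is good through $\eta$, and $Z'$ catches $C\cap V_\eta$.}
\\

{\bf Proof of the Claim.} Let $p=(\alpha,a)\in D$ be met by $X$, and set
$\rho=\max(\alpha,\gamma)+\omega$. Then $\rho\in X$ and $p\in V_\rho$. By elementarity, $X$ contains an
extender whose ultrapower embedding $j:V\rightarrow M$ has critical point $\gamma$ and satisfies
$$j(\gamma)>\rho+\omega,\qquad V_{\rho+\omega}\subseteq M,\qquad j(C)\cap V_\rho=D\cap V_\rho.$$
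The restriction of $j$ to $V_{\gamma+1}$ then belongs to $X$. As $|X|<\kappa<\gamma$, we have
$j(X)=j''X$ and
$$j(Z)=j''Z\subseteq X.\eqno(3)$$

The set $z=X\cap V_{\rho+1}$ lies in $M$ and has size less than $\kappa$ there. Working in $M$, form the
$j(\delta)$-model $j(X)[z]$, and let $Y$ be its restriction to the level $j(\gamma)$. Thus $Y$ is a
$j(\gamma)$-model of $M$ with $j(Z)\cup z\subseteq Y$. By Lemma 1.4 (ii) applied in $M$, each member of
$Y\cap V_{\rho+1}$ has the form $f(s)$ with $f\in j(Z)$ and $s\in z^{<\omega}$. By (3), both $f$ and $s$
belong to $X$. Therefore
$$Y\cap V_{\rho+1}=X\cap V_{\rho+1}.\eqno(4)$$
We check that the following statements hold in $M$.
\begin{enumerate}[(a)]
\item {\sl $Y$ is an end-extension of $j(Z)$.} Indeed $j(Z)\cap j(\gamma)=X\cap\gamma$, and for
$\zeta\in X\cap\gamma$ we have $j(Z)\cap V_\zeta=X\cap V_\zeta=Y\cap V_\zeta$ by (4).
\item {\sl $\rho\in Y\cap j(\gamma)$ and $j(Z)\cap j(\gamma)\subseteq\rho$.} This is because $\rho\in z$
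and $\gamma<\rho<j(\gamma)$.
\item {\sl $Y$ is good through $\rho$.} Let $\nu\in Y$ be a level of $M$ with $\nu\leq\rho$. Then
$\nu<\rho$, and since $V_{\rho+\omega}\subseteq M$, $\nu$ is a level in $V$. By (4), $\nu\in X$ and
$Y|\nu=X|\nu$. As $X$ is good, this $\nu$-model is maximal in $V$, and hence in $M$.
\item {\sl $Y$ catches $j(C)\cap V_\rho$.} Indeed $p\in D\cap V_\rho=j(C)\cap V_\rho$, and $Y$ meets $p$
by (4).
\end{enumerate}
Since $j$ fixes $\kappa$ and $\beta$, the Claim follows by the elementarity of $j$. \hfill$\square$
\\

Let $X'=X[Z'\cap V_\gamma]$. By Lemma 1.4 (ii), $X'\cap V_\gamma=Z'\cap V_\gamma$, so $X'$ is good
through $\eta$. Lemma 2.1 provides a good $\delta$-model $X^*\supseteq X'$ with
$X^*\cap V_\eta=Z'\cap V_\eta$. The $\gamma$-model $X^*|\gamma$ is good. It is an end-extension of $Z$
because $Z\cap\gamma\subseteq\eta$, and it catches $C$ because $Z'$ catches $C\cap V_\eta$.
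\hfill$\square$

\begin{Lem} {\sl Let $\kappa\leq\alpha<\delta$ and $f:P_\kappa(V_\alpha)\rightarrow\kappa$, and let
$\mu<\delta$ be a measurable cardinal greater than $\alpha$ and $\beta$. Suppose $X$ is a good
$\delta$-model that contains $\alpha$, $f$ and $\mu$. Then $f(X\cap V_\alpha)<\ot(X\cap\mu)$.}
\end{Lem}

{\bf Proof.} For $\alpha\leq\eta<\mu$, put
$$a_\eta=\{x\in P_\kappa(V_\eta):f(x\cap V_\alpha)<\ot(x\cap\eta)\},$$
and let $D=\{(\eta,a_\eta):\alpha\leq\eta<\mu\}$. Then $D\in X|\mu$, and we need only show that $X$
catches $D$.

Let $U\in X$ be a nonprincipal $\mu$-complete ultrafilter on $\mu$, and set $\zeta=f(X\cap V_\alpha)$.
Define a continuous chain of $\delta$-models $X_\xi$, $\xi\leq\zeta+2$, by $X_0=X$ and
$X_{\xi+1}=X_\xi[\{\nu_\xi\}]$, where $\nu_\xi\in\bigcap(U\cap X_\xi)$. Note that $\nu_\xi$ exceeds every
ordinal in $X_\xi\cap\mu$. If $\eta\in X_\xi\cap\mu$, then any function in $X_\xi$ from $\mu$ to
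$V_\eta$ is constant on a set in $U\cap X_\xi$, and its value there belongs to $X_\xi$. By Lemma 1.4
(ii) it follows that $X_{\xi+1}\cap V_\eta=X_\xi\cap V_\eta$.

Hence $X'=X_{\zeta+2}$ satisfies $X'\cap V_\eta=X\cap V_\eta$ for all $\eta\in X\cap\mu$, and so it is
good through each such $\eta$. Let $X^*\supseteq X'$ be given by Lemma 2.1. Then $X^*|\mu$ is a good
end-extension of $X|\mu$. In particular $f(X^*\cap V_\alpha)=\zeta$. For $\eta=\nu_{\zeta+1}$ we have
$\ot(X^*\cap\eta)>\zeta$, so $X^*|\mu$ meets $(\eta,a_\eta)$. Since $X|\mu$ is maximal, it catches $D$.
\hfill$\square$

\section{Saturation}

\begin{Pro} {\sl Suppose $\kappa\leq\beta<\delta$ and $A\subseteq P_\kappa(V_\beta)$ is stationary. Then
there is a stationary $S\subseteq P_\kappa(V_{\delta+1})$ with the following properties.
\begin{enumerate}[i)]
\item $J^S_\beta=\{a\subseteq P_\kappa(V_\beta):a\cap A$ is nonstationary$\}$.
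\item $\T(S)$ satisfies the $\delta$-chain condition.
\item If $G$ is $\T(S)$-generic over $V$ and $j:V\rightarrow M$ is the generic ultrapower, then $M$ is
well-founded and closed in $V[G]$ under sequences of length less than $\delta$, $j(\kappa)=\delta$, and
$j''V_\beta\in j(A)$.
\item If $x\cap\kappa\in\kappa$ for every $x\in A$, then $j$ has critical point $\kappa$.
\end{enumerate}}
\end{Pro}

{\bf Proof.} Let $S$ be the set of all good $\delta$-models $X$ such that $X\cap V_\beta\in A$.

Let $a$ be a stationary subset of $A$, and let $F:V_{\delta+1}^{<\omega}\rightarrow V_{\delta+1}$. For a
large regular $\theta$, there is $N\prec H_\theta$ of size less than $\kappa$ such that
$\kappa,\beta,\delta,F\in N$ and $N\cap V_\beta\in a$. Put $X=N\cap V_{\delta+1}$, let $X^*$ be as in
Proposition 2.1 (i), and set $Y=X[X^*\cap V_\delta]$. By Lemma 1.4 (i), $Y\subseteq X^*$, so
$Y\cap V_\delta=X^*\cap V_\delta$. Hence $Y$ is good and $Y\cap V_\beta\in a$. By Lemma 1.4 (iii), $Y$ is
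closed under $F$. This proves both (i) and the stationarity of $S$.

For (ii), let $D\subseteq\T(S)$ be an antichain, and take $\gamma<\delta$ as in Proposition 2.1 (ii).
Let $p\in D$. Almost every $X\in S_p$ contains $D$ and $\gamma$, and since it catches $D$, it meets some
$q_X\in D\cap V_\gamma$. Now $q_X\in X$, so by normality there is $q\in D\cap V_\gamma$ such that
$S_p\cap S_q$ is stationary. Then $p$ and $q$ are compatible, which means that $p=q$. Thus
$D\subseteq V_\gamma$, and $|D|<\delta$.

We turn to (iii). Well-foundedness and closure come from Lemma 1.3, and $j''V_\beta\in j(A)$ comes from
Lemma 1.2. Each $\eta<\delta$ is represented by $x\mapsto\ot(x\cap\eta)$, a function with values in
$\kappa$. So $j(\kappa)\geq\delta$. Conversely, an ordinal below $j(\kappa)$ has the form $[f]$ for some
$f:P_\kappa(V_\alpha)\rightarrow\kappa$. If $\mu<\delta$ is as in Proposition 2.1 (iii), then
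$f(X)<\ot(X\cap\mu)$ for almost all $X\in S$, whence $[f]<\mu$. So $j(\kappa)=\delta$.

Finally, under the assumption of (iv), $j''\kappa=j''V_\beta\cap j(\kappa)$ is an ordinal less than
$j(\kappa)$. This ordinal must be $\kappa$, so $j$ is the identity on $\kappa$ and moves $\kappa$.
\hfill$\square$
\\

The choice of $A$ in the next proof is due to Burke [1].

\begin{Cor} {\sl Suppose $\lambda$ is a cardinal with $\kappa\leq\lambda<\delta$, and $I$ is a proper,
$\kappa$-complete, fine, normal ideal on $P_\kappa(\lambda)$. Then there is a forcing
$\T\subseteq V_\delta$ with the $\delta$-chain condition that adds an elementary embedding
$j:V\rightarrow M$ with critical point $\kappa$ such that $j(\kappa)=\delta$, $M$ is closed in the
extension under sequences of length less than $\delta$, and
$$I=\{B\subseteq P_\kappa(\lambda):\ \Vdash_{\T}\ j''\lambda\notin j(B)\}.$$}
\end{Cor}

{\bf Proof.} Set $\beta=\lambda+\omega$. Let $A$ be the set of all $x\in P_\kappa(V_\beta)$ such that
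$x\cap\kappa\in\kappa$, and $x\cap\lambda\notin B$ for every $B\in I\cap x$. For
$B\subseteq P_\kappa(\lambda)$, put $A_B=\{x\in A:x\cap\lambda\in B\}$. By Proposition 3.1 and Lemma 1.2,
it suffices to show that $A_B$ is stationary exactly when $B\notin I$.

If $B\in I$, then no member of $A_B$ contains $B$, so $A_B$ is nonstationary. Now suppose $B\notin I$,
and let $F:V_\beta^{<\omega}\rightarrow V_\beta$. For a finite $e\subseteq\lambda$, let $c(e)$ be the
closure of $e$ under $F$, a countable set. Since $I$ is $\kappa$-complete, fine and normal, there is
$y\in B$ such that $y\cap\kappa\in\kappa$ and, for every finite $e\subseteq y$,
$$c(e)\cap\lambda\subseteq y\qquad\hbox{and}\qquad y\notin\bigcup(c(e)\cap I).$$
Let $x$ be the union of these sets $c(e)$. Then $x$ is closed under $F$, $x\cap\lambda=y$, and
$x\in A_B$. \hfill$\square$

\begin{Cor} {\sl For every infinite cardinal $\lambda<\delta$, there is a forcing of size $\delta$ with
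the $\delta$-chain condition such that in any generic extension $V[G]$, $\delta=\lambda^+$ and
$(H_{\lambda^+})^V\prec(H_{\lambda^+})^{V[G]}$. This forcing preserves every regular uncountable
cardinal outside the interval $(\lambda,\delta)$ together with its stationary subsets, and it adds no
subset of any cardinal $\tau$ with $2^\tau\leq\lambda$.}
\end{Cor}

{\bf Proof.} Apply Proposition 3.1 with $\kappa=\beta=\lambda^+$ and
$A=\{x\in P_\kappa(V_\kappa):x\cap\kappa\in\kappa\}$. Then $j$ is the identity on $(H_\kappa)^V$, so
$(H_\kappa)^V\prec(H_\delta)^M$. By the closure of $M$, $(H_\delta)^M=(H_\delta)^{V[G]}$ and
$\delta=j(\kappa)$ is the successor of $\lambda$ in $V[G]$. The statements about cardinals that are at
most $\lambda$ follow by elementarity, and those about cardinals that are at least $\delta$ follow from
the chain condition. \hfill$\square$
\\

For $\kappa=\omega_2$, the known way to pass from a $\delta$-saturated tower to a saturated ideal is to
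collapse $\delta$ to $\kappa^+$ and lift $j$. This requires the initial segments of the generic
collapse to lie in $M$. Lemma 2.1 does not supply generic filters for the collapse over good models,
and we do not know whether an $\omega_3$-saturated ideal on $\omega_2$ can be obtained from a Woodin
cardinal.

\end{document}
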